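\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{The pion mass in the multi-flavour Schwinger model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Coleman's scaling law for two-dimensional quantum electrodynamics
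with $N\geq 2$ flavours of mass $m$ and charge $g$. For $m\ll g$, the pion
two-point function of the continuum model has an infinite volume limit, and
its exponential decay rate lies between two constant multiples of
$(m^{N}g)^{1/(N+1)}$. For two flavours this is $m^{2/3}g^{1/3}$. We also
obtain the predicted exponent $\frac{N-1}{N+1}$ of the chiral condensate. The
main tool is a weighted $L^{2}$-estimate for the massive Dirac equation, with
weights that solve local Poisson equations.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic question about a gauge theory with light fermions is how the mass of
the pion depends on the fermion mass. The simplest example is the Schwinger
model with $N\geq 2$ flavours, which has the Euclidean action
\begin{equation}
\int_{\R^{2}}\frac{1}{2g^{2}}|dA|^{2}+\sum_{a=1}^{N}\bar{\psi}_{a}(D_{A}+m)\psi _{a}.
\label{action}
\end{equation}
For $m=0$ it is exactly soluble and has a massless sector, so the expansion in
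powers of $m$ is infrared divergent. By a bosonization argument, Coleman
(\cite{C}) predicted in 1976 that for $N=2$ and $m\ll g$ the pion mass is
proportional to $m^{2/3}g^{1/3}$. For general $N$ the predicted scale is
(\cite{HHI})
\begin{equation}
M=\left( m^{N}g\right) ^{\frac{1}{N+1}}.  \label{scale}
\end{equation}
This law is a common test for lattice and tensor network computations; see
\cite{CDK} for a recent account.

To our knowledge it has not been proved. The argument of Vafa and Witten
(\cite{VW}) works in an arbitrary gauge field and gives a decay rate of order
$m$, which is much smaller than $M$. Fr\"{o}hlich and Seiler (\cite{FS})
constructed the model with one flavour and a Thirring term; there the massless
sector is absent. For several flavours, Gattringer (\cite{G}) proved
convergence of the mass expansion with a Thirring term and a volume cutoff,
and explained why the known methods do not remove the cutoff. The ultraviolet
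problem for a related lattice model is treated in \cite{FMR}.

Let $G_{\Lambda }(x,y)$ be the pion two-point function defined in
(\ref{pion}). The mass term is restricted to a bounded open set $\Lambda $,
and there is no ultraviolet cutoff and no Thirring term. Our main result is

\begin{theorem}
\label{main}Let $N\geq 2$. There are constants $c,C>0$, depending only on
$N$, such that the following holds for $0<m\leq cg$. As
$\Lambda \nearrow \R^{2}$, the measures $G_{\Lambda }(x,x+h)\,dx\,dh$ converge
vaguely on $\{h\neq 0\}$ to a measure $dx\,G(dh)$, with $G$ rotation
invariant. The pion mass
\begin{equation*}
M_{\pi }=-\lim_{t\rightarrow \infty }\frac{1}{t}\log G(\{h_{1}>t\})
\end{equation*}
exists, and
\begin{equation}
c\left( m^{N}g\right) ^{\frac{1}{N+1}}\leq M_{\pi }\leq C\left( m^{N}g\right) ^{\frac{1}{N+1}}.
\label{law}
\end{equation}
\end{theorem}

The lower bound comes from the following estimate, which is uniform in the
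volume. We write $B_{R}(x)$ for the disc of radius $R$ about $x$.

\begin{theorem}
\label{decay}Under the same assumptions, if $R\geq 2/M$ and
$B_{R}(x_{0})\subset \Lambda $, then
\begin{equation}
m^{2}\int_{B_{1/M}(x_{0})}\int_{\Lambda \setminus B_{R}(x_{0})}G_{\Lambda }(x,y)\,dy\,dx\leq Ce^{-cMR}.
\label{decay-est}
\end{equation}
\end{theorem}

As observed by Weingarten (\cite{W}), the two-point function of any flavour
changing bilinear is bounded pointwise by a multiple of $G_{\Lambda }$. So
Theorem \ref{decay} also covers the flavour changing scalar and vector
channels.

The Ward identity expresses the chiral condensate as $m\int G(dh)$. This
integral diverges logarithmically at $h=0$ already for free fermions, so we
cut it off at the length $1/g$. The exponent predicted by Smilga (\cite{S1})
is then given by

\begin{corollary}
\label{condensate}For $0<m\leq cg$, the condensate $\Sigma =m\,G(\{|h|>1/g\})$
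satisfies
\begin{equation*}
c\,m^{\frac{N-1}{N+1}}g^{\frac{2}{N+1}}\leq \Sigma \leq C\,m^{\frac{N-1}{N+1}}g^{\frac{2}{N+1}}.
\end{equation*}
In particular $m\Sigma $ is comparable to $M_{\pi }^{2}$.
\end{corollary}

We treat equal masses and no $\theta $-term. We do not consider the flavour
singlet channel, nor the limit of $M_{\pi }/M$, for which an exact value is
predicted when $N=2$ (\cite{S2}).

\medskip

In two dimensions the half Dirac operators are conjugate to $\bar{\partial}$
and $\partial $ by weights $e^{\pm \varphi }$, where $\varphi $ solves a
Poisson equation (\cite{AC}). We estimate them in the corresponding weighted
$L^{2}$-spaces, a technique due to H\"{o}rmander (\cite{H}) for
$\bar{\partial}$ and developed for Dirac bundles by Ji and Zhu (\cite{JZ}).
The two weights cancel in the current of a solution, but not in its density.
On a square of side $1/M$, both $me^{2\varphi }$ and $me^{-2\varphi }$
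typically have average of order $M$. Hence the mass term acts as if $m$ were
replaced by $M$. Section \ref{sec-dirac} proves this on squares that we call
good. In Sections \ref{sec-gas} and \ref{sec-bad} we show that the other
squares are sparse for the interacting measure. The theorems are proved in
Section \ref{sec-mass}.

\section{Weighted $L^{2}$-estimates for the massive Dirac equation\label{sec-dirac}}

\subsection{Dirac operators and determinants}

We identify $\R^{2}$ with $\mathbb{C}$. In the Lorenz gauge, a connection with
curvature $\Delta \varphi $ has the Dirac operator
\begin{equation*}
D_{\varphi }=\begin{bmatrix}
0 & 2e^{-\varphi }\partial e^{\varphi } \\
2e^{\varphi }\bar{\partial}e^{-\varphi } & 0
\end{bmatrix}.
\end{equation*}
Let $\varphi $ be real and locally H\"{o}lder continuous, and let $\cK$ be
convolution with $1/(2\pi x)$, the inverse of $2\bar{\partial}$. On
$L^{2}(\Lambda )$ and $L^{2}(\Lambda ,\mathbb{C}^{2})$ we define
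\begin{equation}
K_{\varphi }=e^{\varphi }\cK e^{-\varphi },\qquad
T=\begin{bmatrix}
0 & K_{\varphi } \\
-K_{\varphi }^{\ast } & 0
\end{bmatrix},\qquad S=T(1+mT)^{-1}.  \label{ops}
\end{equation}
Thus $S$ is the restriction to $\Lambda $ of the Green's operator of
$D_{\varphi }+m1_{\Lambda }$. Since $T$ is skew-adjoint, $\Vert S\Vert \leq 1/m$.
The operator $K_{\varphi }^{\ast }K_{\varphi }$ is Hilbert--Schmidt, and the
renormalized value of $\det (1+mT)$ is
\begin{equation}
\cD(\varphi )={\det}_{2}(1+m^{2}K_{\varphi }^{\ast }K_{\varphi })
\exp \Big( m^{2}\int_{\Lambda ^{2}}\left( |K_{\varphi }(x,y)|^{2}-|K_{0}(x,y)|^{2}\right) \Big) .
\label{det}
\end{equation}
The subtracted term does not depend on $\varphi $.

Each massless flavour contributes Schwinger's determinant
$\exp (-\frac{1}{2\pi }\int |\nabla \varphi |^{2})$. Together with the Maxwell
action, these give the centred Gaussian law $\mathbf{P}$ on functions modulo
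constants whose covariance $\Gamma $ has the symbol
\begin{equation*}
\widehat{\Gamma }(p)=\frac{g^{2}}{|p|^{2}(|p|^{2}+\mu ^{2})},\qquad \mu ^{2}=\frac{Ng^{2}}{\pi }.
\end{equation*}
Its samples are locally $C^{1/2}$.

\begin{definition}
The model (\ref{action}) with mass term in $\Lambda $ is the probability
measure proportional to $\cD(\varphi )^{N}d\mathbf{P}(\varphi )$. We write
$\langle \cdot \rangle _{\Lambda }$ for its expectation. The \emph{pion
two-point function} is
\begin{equation}
G_{\Lambda }(x,y)=\left\langle |S(x,y)|^{2}\right\rangle _{\Lambda },  \label{pion}
\end{equation}
where $|\cdot |$ is the Hilbert--Schmidt norm of a $2\times 2$ matrix.
\end{definition}

The integrability of $\cD^{N}$ is part of Proposition \ref{limit}. Let
$\gamma _{5}=\mathrm{diag}(1,-1)$. Since $\gamma _{5}S\gamma _{5}=S^{\ast }$,
Wick's rule identifies (\ref{pion}), up to sign, with the correlation of
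$\bar{\psi}_{1}\gamma _{5}\psi _{2}(x)$ and $\bar{\psi}_{2}\gamma _{5}\psi _{1}(y)$.

\begin{lemma}
\label{second}For real $f\in C_{c}^{\infty }(\R^{2})$,
\begin{equation}
V_{\varphi }(f):=\frac{d^{2}}{dt^{2}}\Big|_{t=0}\log \cD(\varphi +tf/2)
=\frac{m^{2}}{2}\int_{\Lambda ^{2}}|S(x,y)|^{2}(f(x)-f(y))^{2}.  \label{V}
\end{equation}
\end{lemma}

\begin{proof}
First restrict the kernel of $\cK$ to $|x-y|>\delta $. Then
$\cD(\varphi +tf/2)$ is a constant times
$\det (1+m^{2}e^{-tf}K_{\varphi }^{\ast }e^{tf}K_{\varphi })$. With $P=mS$,
the second derivative of the logarithm at $t=0$ is
$\frac{1}{2}\tr f^{2}(P+P^{\ast })-\tr (f\gamma _{5}P)^{2}$. Since
$P+P^{\ast }=2P^{\ast }P=2PP^{\ast }$ and $\gamma _{5}P\gamma _{5}=P^{\ast }$,
this equals $\frac{1}{2}\Vert [f,P]\Vert _{\HS}^{2}$. As $\delta \rightarrow 0$,
the determinants converge locally uniformly in $t\in \mathbb{C}$, and
\begin{equation}
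[f,S]=(1+mT)^{-1}[f,T](1+mT)^{-1}  \label{comm}
\end{equation}
converges in Hilbert--Schmidt norm.
\end{proof}

\subsection{Weighted estimates at good sites}

For $j\in \Z^{2}$ let $\Omega _{r}(j)=j+(-r,r)^{2}$. The side of a dyadic
square $b$ is denoted by $\ell _{b}$, and $W(b)=\int_{b}W$. In this subsection
we fix $L\geq 1$, and constants depend only on $L$.

\begin{definition}
\label{good}The site $j$ is \emph{good} for $\varphi $ if there are a function
$\tilde{\varphi}$ with $\varphi -\tilde{\varphi}$ harmonic in $\Omega _{4}(j)$
and positive continuous functions $W_{\pm }$ on $\Omega _{4}(j)$ such that,
with $w_{\pm }=me^{\pm 2\tilde{\varphi}}$,
\begin{equation}
\sum_{\pm }\bigg[ \int_{\Omega _{3}(j)}\Big( w_{\pm }+\frac{W_{\pm }^{2}}{w_{\pm }}\Big)
+\sum_{b}\Big( \frac{\ell _{b}^{6}}{W_{\pm }(b)}+\frac{W_{\pm }(b)^{3/2}}{\ell _{b}^{1/2}}\Big) \bigg] <L.
\label{good-ineq}
\end{equation}
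Here $b$ runs over the closed dyadic squares in $\overline{\Omega _{3}(j)}$
with $\ell _{b}\leq 1$. Otherwise $j$ is \emph{bad}.
\end{definition}

Being good is an open condition on $\varphi $ for locally uniform convergence.
By a \emph{solution} we mean an $L^{2}$ spinor $u=(u_{1},u_{2})$ with
$(D_{\varphi }+m)u=0$. Then $e^{-\varphi }u_{1}$ and $e^{\varphi }u_{2}$ are
locally in $W^{1,p}$ for all $p<\infty $. At a good site, write
$\varphi -\tilde{\varphi}=\mathrm{Re}\,a$ with $a$ holomorphic, and put
$h=e^{a-\varphi }u_{1}$, $k=e^{\varphi -\bar{a}}u_{2}$. We have
\begin{equation}
2\bar{\partial}h=-w_{-}k,\quad 2\partial k=-w_{+}h,\quad
m|u|^{2}=w_{+}|h|^{2}+w_{-}|k|^{2},\quad \bar{u}_{1}u_{2}=\bar{h}k.  \label{hk}
\end{equation}
The same formulas with $a=0$ show that every solution satisfies
\begin{equation}
2\partial (\bar{u}_{1}u_{2})=-m|u|^{2}.  \label{current}
\end{equation}
The trivial bound $2|\bar{u}_{1}u_{2}|\leq |u|^{2}$ leads to a decay rate of
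order $m$. The next proposition gains a factor $m$.

\begin{proposition}
\label{local}Let $j$ be good, and consider solutions in a fixed neighbourhood
$O$ of $\overline{\Omega _{3}(j)}$.

\begin{enumerate}
\item For every solution $u$ and every $\zeta \in C_{c}^{1}(\Omega _{1}(j))$,
\begin{equation}
\Big| \int \zeta \,\bar{u}_{1}u_{2}\Big| \leq Cm\Vert \zeta \Vert _{C^{1}}\int_{\Omega _{2}(j)}|u|^{2}.
\label{flux}
\end{equation}

\item If $Y$ is a bounded operator from a Hilbert space to
$L^{2}(O,\mathbb{C}^{2})$ whose range consists of solutions, then
$\Vert 1_{\Omega _{2}(j)}Y\Vert _{\HS}\leq C\Vert Y\Vert $.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $j$ from the notation. We first construct, on each square $b$ of
Definition \ref{good}, a probability density $p_{b}$ with
\begin{equation}
\int \frac{p_{b}^{2}}{w_{+}}\leq C\ell _{b}^{-12},\qquad
\sup_{y}\int \frac{p_{b}(x)}{|x-y|}dx\leq C\ell _{b}^{-18}.  \label{pb}
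\end{equation}
Let $W=1_{\Omega _{3}}W_{+}$ and $I(x)=\int W(y)|x-y|^{-1}dy$. Then
$\int W\leq L$ and $I(x)\leq L+C\sum_{b:\,x\in 3b}W(b)/\ell _{b}$. By
(\ref{good-ineq}) and Young's inequality,
\begin{equation*}
\int I^{1/2}W\leq C+C\sum_{b}\ell _{b}^{-1/2}W(b)^{1/2}W(3b)\leq C.
\end{equation*}
Since $W(b)\geq \ell _{b}^{6}/L$, the set $F=b\cap \{I\leq C\ell _{b}^{-12}\}$
satisfies $W(F)\geq \ell _{b}^{6}/2L$ when $C$ is large. If $x^{\prime }$ is a
point of $F$ nearest to $y$, then $|x-x^{\prime }|\leq 2|x-y|$ on $F$, so
$\int_{F}W(x)|x-y|^{-1}dx\leq 2I(x^{\prime })$. Hence $p_{b}=1_{F}W/W(F)$
satisfies (\ref{pb}).

Now let $r\in \{2,3\}$ and $\mathsf{e}^{2}=m\int_{\Omega _{r}}|u|^{2}$. By
(\ref{hk}),
\begin{equation}
h=h_{0}-\cK(1_{\Omega _{r}}w_{-}k),\qquad \int_{\Omega _{r}}w_{-}|k|\leq C\mathsf{e},  \label{split}
\end{equation}
where $h_{0}$ is bounded and holomorphic in $\Omega _{r}$. Integrating against
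$p_{b}$ gives $\inf_{b}|h_{0}|\leq C\ell _{b}^{-18}\mathsf{e}$ for
$b\subset \Omega _{r}$. Let $\delta $ be the distance to $\partial \Omega _{r}$,
and let $x$ maximize $\delta ^{18}|h_{0}|$. Then
$|h_{0}|\leq 2^{18}|h_{0}(x)|$ on $B_{\delta (x)/2}(x)$. By Cauchy's estimate,
$|h_{0}|\geq |h_{0}(x)|/2$ on a dyadic square of side at least $c\delta (x)$.
Therefore $\delta ^{18}|h_{0}|\leq C\mathsf{e}$ in $\Omega _{r}$.

Let $\zeta \in C_{c}^{1}(\Omega _{r-1/2})$. By partial fractions,
\begin{equation*}
\Big| \int \frac{\zeta (y)\,dy}{(x-y)(y-x^{\prime })}\Big|
=2\pi \frac{|\cK\zeta (x)-\cK\zeta (x^{\prime })|}{|x-x^{\prime }|}\leq C\Vert \zeta \Vert _{C^{1}}.
\end{equation*}
Together with (\ref{split}) and the bound on $h_{0}$, this gives
\begin{equation}
\Vert \zeta h\Vert _{L^{1}}+\Vert \cK(\zeta h)\Vert _{L^{\infty }}\leq C\Vert \zeta \Vert _{C^{1}}\mathsf{e}.
\label{cauchy}
\end{equation}
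The same estimates hold for $\bar{k}=k_{0}-\cK(1_{\Omega _{r}}w_{+}\bar{h})$.
For $r=2$ we obtain
\begin{equation*}
\Big| \int \zeta h\bar{k}\Big| =\Big| \int \zeta hk_{0}+\int_{\Omega _{2}}\cK(\zeta h)\,w_{+}\bar{h}\Big|
\leq C\Vert \zeta \Vert _{C^{1}}\mathsf{e}^{2},
\end{equation*}
which is equivalent to (\ref{flux}).

For the second part take $r=3$ and a real $\zeta $ equal to $1$ on
$\Omega _{2}$. Let $\tilde{u}=(w_{+}^{1/2}h,w_{-}^{1/2}k)$, and let
$\tilde{T}$ be the operator (\ref{ops}) for $\tilde{\varphi}$ and
$\Omega _{3}$. By (\ref{hk}),
\begin{equation*}
(1+m\tilde{T})(\zeta \tilde{u})=Ju:=2\Big( w_{+}^{1/2}\,\cK(h\bar{\partial}\zeta ),\
w_{-}^{1/2}\,\overline{\cK(\bar{k}\bar{\partial}\zeta )}\Big) .
\end{equation*}
By (\ref{cauchy}), the two components of $Ju(x)$ are linear functionals of
$u\in L^{2}$ of norm at most $C(mw_{\pm }(x))^{1/2}$. Hence
$\Vert JY\Vert _{\HS}^{2}\leq Cm\Vert Y\Vert ^{2}$. Since
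$\Vert (1+m\tilde{T})^{-1}\Vert \leq 1$ and $|\tilde{u}|^{2}=m|u|^{2}$, the
second part follows.
\end{proof}

Join two sites by an edge if $|j-j^{\prime }|_{\infty }=1$. An edge has cost
$0$ if both ends are bad, and cost $1$ otherwise. Let $P_{n}(j)$ be the least
cost of a path from $j$ to $\{|j^{\prime }|_{\infty }\geq n\}$.

\begin{proposition}
\label{agmon}Let $B_{R}(0)\subset \Lambda $, $R\geq C$ and
$n=\lfloor R/2\rfloor $. If $P_{n}(0)>n/2$, then
\begin{equation*}
m^{2}\Vert 1_{B_{1}(0)}S1_{\Lambda \setminus B_{R}(0)}\Vert _{\HS}^{2}\leq Ce^{-cR}.
\end{equation*}
\end{proposition}

\begin{proof}
We use a weight of Agmon type (\cite{A}). Let $\chi _{j}=\chi _{0}(\cdot -j)$
be a smooth partition of unity with $\chi _{j}$ supported in $\Omega _{1}(j)$.
For $0<\alpha <1$ set $\rho =\sum_{j}\chi _{j}(e^{\alpha P_{n}(j)}-1)$. Then
\begin{equation*}
\partial \rho =\sum_{j,j^{\prime }}\chi _{j^{\prime }}\,\partial \chi _{j}\,
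\big( e^{\alpha P_{n}(j)}-e^{\alpha P_{n}(j^{\prime })}\big) .
\end{equation*}
A term is nonzero only if $j,j^{\prime }$ are adjacent and one of them is good.
Let $\mathcal{G}$ be the set of good sites with $|j|_{\infty }\leq n$. For a
solution $u$ in $B_{R}(0)$, (\ref{current}) and (\ref{flux}) give
\begin{equation*}
\int \rho |u|^{2}=\frac{2}{m}\int \partial \rho \,\bar{u}_{1}u_{2}
\leq C\alpha \sum_{j\in \mathcal{G}}\int_{\Omega _{2}(j)}(1+\rho )|u|^{2}.
\end{equation*}
For small $\alpha $ it follows that
$\int \rho |u|^{2}\leq \sum_{j\in \mathcal{G}}\int_{\Omega _{2}(j)}|u|^{2}$.
Apply this to the images of an orthonormal basis under
$Y=S1_{\Lambda \setminus B_{R}(0)}$. The second part of Proposition
\ref{local} gives $\Vert \rho ^{1/2}Y\Vert _{\HS}^{2}\leq Cn^{2}/m^{2}$.
Finally $\rho \geq e^{\alpha (n/2-1)}-1$ on $B_{1}(0)$.
\end{proof}

\section{The Coulomb gas\label{sec-gas}}

From now on, constants depend only on $N$ unless stated otherwise. We put
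\begin{equation*}
\theta =1/N,\qquad \lambda =m\mu ^{\theta },\qquad \tau _{r}=r+1/\mu .
\end{equation*}
The model is covariant under dilations, and $m,g,\mu $ are inverse lengths.
\emph{We choose the unit of length so that $\lambda $ equals a small constant},
which is fixed in Section \ref{sec-bad} and depends only on $N$. In these
units $M$ is a constant, and the assumption $m\leq cg$ says that $\mu $ is
large. In particular we assume $\mu \geq 1$.

\subsection{Regularization and correlation inequalities}

Let $\eta $ be a smooth radial probability density supported in $B_{1/2}(0)$,
and let $\eta _{\eps}=\eps^{-2}\eta (\cdot /\eps)$ for $\eps\leq 1/\mu $. A
particle is a triple $\xi =(x,\sigma ,a)\in \Lambda \times \{\pm 1\}\times \{1,\dots ,N\}$.
A configuration of $n$ particles has the charge density $Q=(Q_{1},\dots ,Q_{N})$,
where $Q_{a}=\sum_{a_{i}=a}\sigma _{i}\eta _{\eps}(\cdot -x_{i})$. We write
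$Q(f)=\sum_{a}\int Q_{a}f_{a}$. For a covariance $\cC$, let $\E^{\cC}$ be the
expectation in the gas with weights
\begin{equation*}
\frac{z^{n}}{n!}e^{-\frac{1}{2}(Q,\cC Q)},\qquad z=c_{0}m/\eps.
\end{equation*}

Let $\Pi $ be the orthogonal projection of $\R^{N}$ onto $(1,\dots ,1)$, and
\begin{equation}
\cC^{\mu }=4\pi (-\Delta +\mu ^{2}\Pi )^{-1}=\cC^{0}-4N\Gamma \Pi .  \label{cov}
\end{equation}
For $\cC^{\mu }$ and $\cC^{0}$ we admit only configurations that are neutral in
each flavour. We fix $c_{0}$ so that, for one flavour and $\cC^{0}$,
\begin{equation}
z^{n}e^{-\frac{1}{2}(Q,\cC^{0}Q)}=\Big( \frac{m}{2\pi }\Big) ^{n}\prod_{i<j}|x_{i}-x_{j}|^{2\sigma _{i}\sigma _{j}}
\label{free}
\end{equation}
whenever all distances exceed $\eps$. This is possible by Newton's theorem.
By Cauchy's identity, (\ref{free}) equals $|\det mK_{0}(x_{i},x_{j})|^{2}$,
where $i$ runs over the positive and $j$ over the negative charges.

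Let $Z_{\eps}(\varphi )$ be the partition function of this one-flavour gas
with the extra factor $e^{2Q(\varphi )}$, and put
$\cD_{\eps}(\varphi )=Z_{\eps}(\varphi )/Z_{\eps}(0)$. By (\ref{cov}), the gas
with covariance $\cC^{\mu }$ is the $Q$-marginal of a law $\mathbb{P}_{\eps}$ of
$(\varphi ,Q)$ with the following properties.

\begin{enumerate}
\item[(P1)] The law of $\varphi $ is proportional to
$\cD_{\eps}^{N}d\mathbf{P}$. Given $\varphi $, the mean of $e^{Q(f)}$ is
$\prod_{a}\cD_{\eps}(\varphi +f_{a}/2)/\cD_{\eps}(\varphi )$.

\item[(P2)] Given $Q$, the field $\varphi -2\Gamma \sum_{a}Q_{a}$ has law $\mathbf{P}$.
\end{enumerate}

We use a finite range decomposition as in \cite{B}. Take a real even function
$a_{0}$ with Fourier transform in $C_{c}^{\infty }(-\frac{1}{2},\frac{1}{2})$,
and let $\Phi (s)=\int_{s}^{\infty }ta_{0}(t)^{2}dt$, normalized by
$\int_{0}^{\infty }s\Phi (s)ds=4\pi $. The function $\Phi $ is even, Schwartz,
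and decreasing on $[0,\infty )$. By the Paley--Wiener theorem, $\Phi (|\cdot |)$
on $\R^{3}$ is the Fourier transform of a smooth function supported in the
unit ball. So the function $\Psi _{s}$ on $\R^{2}$ with Fourier transform
$\Phi (\sqrt{|p|^{2}+s^{2}})$ is supported in the unit disc, and
\begin{equation*}
\Psi _{0}(0)=2,\qquad \Vert \Psi _{s}\Vert _{C^{2}}\leq C(1+s)^{-4},\qquad
\Vert \Psi _{s}-\Psi _{0}\Vert _{\infty }\leq Cs.
\end{equation*}
The covariances
\begin{equation*}
\cC_{t}(x)=\int_{0}^{t}\big( \Psi _{0}(x/r)(1-\Pi )+\Psi _{\mu r}(x/r)\Pi \big) \frac{dr}{r}
\end{equation*}
increase to $\cC^{\mu }$ as $t\rightarrow \infty $, and they decrease in
$\mu $. They vanish for $|x|>t$, and
\begin{equation}
\cC_{t}^{ab}(x)=2\delta _{ab}\log \frac{t}{|x|}-2\theta \log \frac{\tau _{t}}{\tau _{|x|}}+O(1)
\qquad (|x|\leq t).  \label{log}
\end{equation}

Let $\vartheta $ be a centred Gaussian field with covariance $\cC$, and let
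$[\cdot ]$ be its expectation after weighting by
$\exp (2z\sum_{a}\int_{\Lambda }\cos (\eta _{\eps}\ast \vartheta _{a}))$.
Expanding this weight gives the sine-Gordon identity
\begin{equation}
\E^{\cC}e^{Q(\cC\gamma )}=e^{\frac{1}{2}(\gamma ,\cC\gamma )}[\cos \vartheta (\gamma )].  \label{SG}
\end{equation}
We need the following inequalities, which are proved by Ginibre's method (\cite{Gi}).

\begin{theorem}
(Fr\"{o}hlich and Park, Section 3 of \cite{FP})\label{FP} Let a centred
Gaussian field $\vartheta $ with covariance $\cC$ be weighted by
$\exp \int \cos \vartheta (\gamma ^{\prime })\,d\nu (\gamma ^{\prime })$, where
$\nu $ is a finite positive measure on real test functions. Then the mean of
$\cos \vartheta (\gamma )$ is nondecreasing in $\nu $, and nonincreasing in
$\cC$ for the order of quadratic forms.
\end{theorem}

For $f\in C_{c}^{\infty }(\R^{2})$ put $Q_{12}(f)=\int (Q_{1}-Q_{2})f$. Let
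$f^{\ast }$ be the reflection of $f$ in the line $x_{1}=0$.

\begin{lemma}
\label{corr}
\begin{enumerate}
\item If $\gamma \in C_{c}^{\infty }(\R^{2},\R^{N})$ has integral zero, or if
$\gamma =\Pi \gamma \in L^{2}$, then
\begin{equation}
\E^{\cC^{\mu }}e^{Q(\cC^{\mu }\gamma )}\leq e^{\frac{1}{2}(\gamma ,(\cC^{\mu }-\cC_{1})\gamma )}\,
\E^{\cC_{1}}e^{Q(\cC_{1}\gamma )}.  \label{compare}
\end{equation}

\item $\E^{\cC^{\mu }}e^{Q_{12}(f)}\leq e^{\Vert \nabla f\Vert _{2}^{2}/4\pi }$, and
$\cD_{\eps}(h)\leq e^{\Vert \nabla h\Vert _{2}^{2}/2\pi }$ whenever $\nabla h\in L^{2}$.

\item $\E^{\cC^{\mu }}Q_{12}(f)^{2}$ is nondecreasing in $\Lambda $, and it is at
least $\E^{\cC^{0}}Q_{12}(f)^{2}$.

\item Let $\Lambda $ be symmetric about $x_{1}=0$ and at distance more than
$\eps$ from this line. If $f$ is supported in $x_{1}>0$, then
$\E^{\cC^{\mu }}Q_{12}(f)Q_{12}(f^{\ast })\leq 0$.
\end{enumerate}
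\end{lemma}

\begin{proof}
Add to $\cC_{t}$ the constant kernel $t\,\mathrm{Id}$. As $t\rightarrow \infty $
this suppresses the non-neutral configurations, and the gas converges to the
one with covariance $\cC^{\mu }$. The convergence is dominated, because all
weights are at most $z^{n}/n!$. The same is true for $\mu =0$. So (\ref{SG}) and
Theorem \ref{FP} apply to $\cC^{\mu }$ and $\cC^{0}$ when $\int \gamma =0$.

This gives (\ref{compare}) in the first case. The second case follows since
test functions of integral zero are dense in $L^{2}$ and $\cC^{\mu }\Pi $ is
bounded. Next let
\begin{equation}
\gamma _{f}=-\frac{1}{4\pi }\Delta f\cdot (1,-1,0,\dots ,0).  \label{gammaf}
\end{equation}
For both $\cC=\cC^{\mu }$ and $\cC=\cC^{0}$ we have $Q(\cC\gamma _{f})=Q_{12}(f)$
and $(\gamma _{f},\cC\gamma _{f})=\Vert \nabla f\Vert _{2}^{2}/2\pi $. Part 2
follows from (\ref{SG}) and its one-flavour version, since $\cos \leq 1$. At
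second order, (\ref{SG}) reads
\begin{equation*}
\E^{\cC}Q_{12}(f)Q_{12}(f^{\prime })=\frac{1}{2\pi }(\nabla f,\nabla f^{\prime })
-[\vartheta (\gamma _{f})\vartheta (\gamma _{f^{\prime }})].
\end{equation*}
So part 3 follows from Theorem \ref{FP} applied to small multiples of
$\gamma _{f}$.

The neutral gas is also the limit, as $\delta \rightarrow 0$, of the gas given
by the free field with covariance $4\pi (-\Delta +\mu ^{2}\Pi +\delta )^{-1}$
plus an independent uniform constant in $[0,2\pi ]^{N}$. This field is
reflection positive. In part 4 the weight is the product of a function of the
field in $x_{1}>0$ and its reflection. Hence
$[\vartheta (\gamma _{f})\vartheta (\gamma _{f^{\ast }})]\geq 0$.
\end{proof}

\subsection{A weighted Mayer expansion}

We estimate the right side of (\ref{compare}) by the method of Brydges and
Kennedy (\cite{BK}), including their use of the neutrality of dipoles. We add
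a weight, so that the test function may have logarithmic peaks.

Let $U_{t}=\eta _{\eps}\ast \eta _{\eps}\ast \cC_{t}$ for $\eps\leq t\leq 1$, and
$U_{t}=(2t/\eps-1)U_{\eps}$ for $\eps/2\leq t\leq \eps$. The derivative
$\dot{U}_{t}$ is positive semidefinite, is supported in $|x|\leq 4t$, and
satisfies $|\nabla ^{i}\dot{U}_{t}|\leq Ct^{-1-i}$ for $i\leq 2$. For sets $I,J$
of particles let
\begin{equation*}
U_{t}(I,J)=\sum_{i\in I,\,j\in J}\sigma _{i}\sigma _{j}U_{t}^{a_{i}a_{j}}(x_{i}-x_{j}).
\end{equation*}
Let $v_{t}(I)$ be the Ursell functions (connected parts) of the weights
$z^{|I|}e^{-U_{t}(I,I)/2}$. Put $v_{t}=0$ for $t<\eps/2$, and
$\bar{v}_{t}=\sup_{\eps}|v_{t}|$.

A \emph{dipole} is a pair of particles with equal flavours and opposite signs.
Put $\omega _{t}(I)=\min (1,|x_{1}-x_{2}|/t)$ for dipoles, and $\omega _{t}(I)=1$
for all other $I$. Let $X\subset \R^{2}$ be a finite set, possibly empty, with
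mutual distances at least $1$, and define
\begin{equation*}
d(x)=\min (1,\mathrm{dist}(x,X)),\qquad \varpi (x)=\tau _{d(x)}^{-2\theta },\qquad
\beta (x)=d(x)^{-1/8},
\end{equation*}
\begin{equation*}
\Vert v_{t}\Vert _{n}=\sup_{\xi _{1}}\frac{1}{\beta (x_{1})}\int (\omega _{t}\bar{v}_{t})(\xi _{1},\dots ,\xi _{n})
\prod_{i=2}^{n}\varpi (x_{i})\,d\xi _{i}.
\end{equation*}

\begin{lemma}
\label{mayer}We have $\Vert v_{1}\Vert _{n}\leq n^{n-2}(C\lambda )^{n}$. For a
dipole of length $r$,
\begin{equation}
\bar{v}_{1}\leq C\lambda ^{2}\tau _{r}^{2\theta }r^{-2}1_{r\leq 4}.  \label{dipole}
\end{equation}
Here $C$ does not depend on $\lambda $. The same bounds hold for one flavour
and $\mu =0$, with $\theta =0$, $\tau \equiv 1$, $\lambda =m$ and $\eps\leq 1$.
\end{lemma}

\begin{proof}
For $t\geq \eps$ and $|x|\leq 4t$, (\ref{log}) holds for $U_{t}$ with
$\max (|x|,\eps)$ in place of $|x|$. For $t\leq \eps$, $U_{t}$ is bounded. Hence
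\begin{equation*}
v_{t}(\xi )=ze^{-U_{t}^{aa}(0)/2}\leq z_{t}:=C\lambda \tau _{t}^{\theta }/t.
\end{equation*}
For a pair at distance $r$ we have
$v_{t}(\xi _{1},\xi _{2})=v_{t}(\xi _{1})v_{t}(\xi _{2})(e^{-U_{t}(\xi _{1},\xi _{2})}-1)$.
The last factor vanishes for $r>4t$. Its modulus is at most
$C(t/r)^{2}(\tau _{r}/\tau _{t})^{2\theta }$ for dipoles, and at most $Ct/r$
for other pairs, because $2\theta \leq 1$. This gives (\ref{dipole}), and
$\omega _{t}\bar{v}_{t}\leq Cz_{t}^{2}t/r$ for all pairs.

Since $\varpi (y)\leq \tau _{t}^{-2\theta }(1+t/d(y))$, we have
\begin{equation}
\int_{B_{4t}(x)}\frac{t\,\varpi (y)}{|x-y|}dy\leq Ct^{2}\tau _{t}^{-2\theta }\beta (x),\qquad
\int_{B_{4t}(x)}\varpi \beta \leq Ct^{15/8}\tau _{t}^{-2\theta }.  \label{balls}
\end{equation}
Put $\kappa _{t}=z_{t}t^{15/8}\tau _{t}^{-2\theta }$. We claim that
\begin{equation}
\Vert v_{t}\Vert _{n}\leq n^{n-2}z_{t}(C_{1}\kappa _{t})^{n-1}  \label{induct}
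\end{equation}
for a constant $C_{1}$. For $n\leq 2$ this follows from the bounds above. For
$n\geq 3$ we use the equation of \cite{BK},
\begin{equation*}
\dot{v}_{t}(I)=-\tfrac{1}{2}\dot{U}_{t}(I,I)v_{t}(I)
-\tfrac{1}{2}\sum_{I=I_{1}\sqcup I_{2}}\dot{U}_{t}(I_{1},I_{2})v_{t}(I_{1})v_{t}(I_{2}),
\end{equation*}
where $I_{1},I_{2}$ are nonempty, $\dot{U}_{t}(I,I)\geq 0$ and $v_{\eps/2}(I)=0$.
The bounds on $\nabla ^{i}\dot{U}_{t}$ give
\begin{equation*}
|\dot{U}_{t}(I_{1},I_{2})|\leq \frac{C}{t}\,\omega _{t}(I_{1})\omega _{t}(I_{2})
\sum_{i\in I_{1},\,j\in I_{2}}1_{|x_{i}-x_{j}|\leq 4t}.
\end{equation*}
Suppose $1\in I_{1}$. We integrate first over $I_{2}\setminus \{j\}$, then over
$\xi _{j}$ using (\ref{balls}), and last over $I_{1}\setminus \{1\}$. By
induction and the identity
$\sum_{k=1}^{n-1}\binom{n}{k}k^{k-1}(n-k)^{n-k-1}=2(n-1)n^{n-2}$, we get
\begin{equation*}
\Vert v_{t}\Vert _{n}\leq C(n-1)n^{n-2}C_{1}^{n-2}\int_{0}^{t}z_{s}\kappa _{s}^{n-1}\frac{ds}{s}.
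\end{equation*}
The function $z_{s}\kappa _{s}^{n-1}$ is a multiple of
$s^{7(n-1)/8-1}\tau _{s}^{-\theta (n-2)}$. Its logarithmic derivative with
respect to $\log s$ is at least $(3n-7)/8\geq (n-1)/8$. So the integral is at
most $8z_{t}\kappa _{t}^{n-1}/(n-1)$, and (\ref{induct}) follows if
$C_{1}\geq 8C$.
\end{proof}

\begin{corollary}
\label{laplace}Let $A\geq 1$, and let $\lambda $ be small in terms of $A$ and
$N$. Let $f:\R^{2}\rightarrow \R^{N}$ be Lipschitz.

\begin{enumerate}
\item If $|f_{a}|\leq 1$, then
$\log \E^{\cC_{1}}e^{Q(f)}\leq C(\Vert f\Vert _{1}+\mu ^{-1}\Vert \nabla f\Vert _{1})$.

\item If $e^{|f_{a}|}\leq A\varpi $, $|\nabla f|\leq A\mu $, and $f$ is supported
within distance $A$ of $X$, then $\log \E^{\cC_{1}}e^{Q(f)}\leq C_{A}|X|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\eps\leq 1/\mu $, we may replace $f$ by $\eta _{\eps}\ast f$, after
enlarging $A$. In part 1 take $X=\varnothing $. By Lemma \ref{mayer} the Mayer
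series converge, and
\begin{equation*}
\log \E^{\cC_{1}}e^{Q(f)}=\sum_{n\geq 1}\frac{1}{n!}\int v_{1}(\xi _{1},\dots ,\xi _{n})
\big( e^{\sum_{i}\sigma _{i}f_{a_{i}}(x_{i})}-1\big) .
\end{equation*}
We have $|e^{\sum s_{i}}-1|\leq e^{\sum |s_{i}|}\sum_{i}\min (1,|s_{i}|)$. So the
terms other than dipoles sum to at most
$C_{A}\int \min (1,|f|)\varpi \beta $, which is as required in both parts.

For dipoles we use (\ref{dipole}). In part 1 they contribute at most
\begin{equation*}
C\int_{|h|\leq 4}\tau _{|h|}^{2\theta }|h|^{-2}\min (\Vert f\Vert _{1},|h|\Vert \nabla f\Vert _{1})\,dh,
\end{equation*}
and we split this integral at $|h|=1/\mu $. In part 2, the dipoles of length
$r\leq 1/\mu $ contribute at most $C_{A}|X|$, because $|f(x)-f(y)|\leq A\mu r$.
The longer ones contribute at most
\begin{equation*}
C_{A}\int_{\mathrm{dist}(x,X)\leq A+4}\varpi (x)\int_{B_{4}(x)}|x-y|^{2\theta -2}\varpi (y)\,dy\,dx.
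\end{equation*}
The inner integral is at most $C\beta (x)$, so this is at most $C_{A}|X|$.
\end{proof}

\subsection{Removing the ultraviolet cutoff}

The next lemma is a form of the Coleman correspondence at the free fermion
point (see \cite{D}, \cite{BW}). We include a proof for our regularization. In
the proofs of this subsection, constants may depend on $\Lambda ,m,g$, and
$\Lambda ^{\prime }$ is a disc containing the $1$-neighbourhood of $\Lambda $.

\begin{lemma}
\label{bosonize}For $\varphi \in C^{1/2}(\Lambda ^{\prime })$ we have
$\cD_{\eps}(\varphi )\rightarrow \cD(\varphi )/\cD(0)$ as $\eps\rightarrow 0$. On
each bounded subset of $C^{1/2}(\Lambda ^{\prime })$, $\cD_{\eps}$ is bounded
uniformly for small $\eps$.
\end{lemma}

\begin{proof}
For this proof only, choose the unit of length so that
$me^{2\Vert \varphi \Vert _{\infty }}$ is small, and use Lemma \ref{mayer} for
one flavour and $\mu =0$. Let $\vartheta $ be the smooth Gaussian field with
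covariance $\cC^{0}-\cC_{1}$ modulo constants, plus an independent uniform
constant in $[0,2\pi ]$. With $\chi =\eta _{\eps}\ast (2\varphi +i\vartheta )$,
\begin{equation*}
Z_{\eps}(\varphi )=\E\exp \sum_{n\geq 1}\frac{1}{n!}\int v_{1}(\xi _{1},\dots ,\xi _{n})\,e^{\sum_{i}\sigma _{i}\chi (x_{i})}.
\end{equation*}
Let $d_{\eps}$ be the dipole part of the exponent for $\chi =0$. After we
subtract it, the dipoles carry the factor $e^{\chi (x)-\chi (y)}-1$. By Lemma
\ref{mayer}, the exponent is then at most
$C(1+\Vert \nabla \vartheta \Vert _{L^{\infty }(\Lambda ^{\prime })})$ in
modulus, and it converges as $\eps\rightarrow 0$ by dominated convergence. Hence
$e^{-d_{\eps}}Z_{\eps}(\varphi )$ is bounded and converges. This remains true for
complex masses in a disc containing $m$, so the limit is analytic in the mass.

We compute the Taylor coefficients of its logarithm. The Ursell function of
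the full gas is a sum over partitions of the particles. Each term is
$\prod_{I}v_{1}(I)$ times the joint cumulant of the variables
$e^{i\vartheta (Q_{I})}$, where $Q_{I}$ is the charge of the block $I$. If there
are at least two blocks, we may subtract $1$ from each variable, which gains a
factor $\omega _{1}(I)$. So for $n\geq 3$ the Ursell function has an integrable
majorant independent of $\eps$. Off the diagonals and for small $\eps$, it is the
connected part of the determinant in (\ref{free}), that is, the sum over
cyclic permutations. Thus the term of order $2k\geq 4$ tends to
$(-1)^{k-1}m^{2k}\tr(K_{\varphi }^{\ast }K_{\varphi })^{k}/k$. Odd orders vanish.
The term of order two, minus its value for $\varphi =0$, tends to the exponent
in (\ref{det}). So the limit is $e^{c^{\prime }m^{2}}\cD(\varphi )$, with
$c^{\prime }$ independent of $\varphi $.
\end{proof}

\begin{proposition}
\label{limit}The function $\cD^{N}$ is $\mathbf{P}$-integrable, and the law of
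$\varphi $ under $\mathbb{P}_{\eps}$ converges to
$\langle \cdot \rangle _{\Lambda }$ in total variation. For
$f\in C_{c}^{\infty }(\R^{2})$,
\begin{equation}
\cV_{\Lambda }(f):=\frac{m^{2}}{2}\int_{\Lambda ^{2}}G_{\Lambda }(x,y)(f(x)-f(y))^{2}
=\frac{1}{2}\lim_{\eps\rightarrow 0}\E^{\cC^{\mu }}Q_{12}(f)^{2},  \label{variance}
\end{equation}
and, with an absolute constant $C$,
\begin{equation}
\left\langle V_{\varphi }(f)^{2}\right\rangle _{\Lambda }\leq C\Vert \nabla f\Vert _{2}^{4}.  \label{fourth}
\end{equation}
\end{proposition}

\begin{proof}
The Cameron--Martin norm of $\mathbf{P}$ is given by
$\Vert h\Vert _{\ast }^{2}=\frac{N}{\pi }\Vert \nabla h\Vert _{2}^{2}+g^{-2}\Vert \Delta h\Vert _{2}^{2}$.
Let $\mathcal{E}(h)$ be the least Dirichlet integral of an extension of
$h|_{\Lambda ^{\prime }}$ to $\R^{2}$. By Rellich's theorem, the supremum
$\kappa $ of $\frac{N}{\pi }\mathcal{E}(h)$ over $\Vert h\Vert _{\ast }\leq 1$ is
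attained. Hence $\kappa <1$, since a harmonic function with $\nabla h\in L^{2}$
is constant. By Lemma \ref{corr},
$N\log \cD_{\eps}(h)\leq \frac{\kappa }{2}\Vert h\Vert _{\ast }^{2}$.

Let $\mathcal{B}$ be a ball of $C^{1/2}(\Lambda ^{\prime })$ modulo constants with
$\mathbf{P}(\mathcal{B})\geq 1/2$, and let
$s(\varphi )=\inf \{\Vert h\Vert _{\ast }:\varphi -h\in \mathcal{B}\}$. The
Gaussian isoperimetric inequality (\cite{Bo}) gives
$\mathbf{P}(s>r)\leq e^{-r^{2}/2}$. Fix $t\in (\kappa ,1)$. The function
$\log \cD_{\eps}$ is convex, so by Lemma \ref{bosonize}, for $\varphi -h\in \mathcal{B}$,
\begin{equation*}
\log \cD_{\eps}(\varphi +f)\leq (1-t)\log \cD_{\eps}\Big( \frac{\varphi -h+f}{1-t}\Big)
+t\log \cD_{\eps}\Big( \frac{h}{t}\Big) \leq C_{f}+\frac{\kappa \Vert h\Vert _{\ast }^{2}}{2Nt}.
\end{equation*}
This gives the integrable majorant
\begin{equation}
\cD_{\eps}(\varphi +f)^{N}\leq C_{f}\,e^{\kappa s(\varphi )^{2}/2t}.  \label{majorant}
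\end{equation}
The first two assertions follow. By (P1), the Laplace transform of $Q_{12}(f)$
converges at every $r\in \R$ to
\begin{equation*}
\left\langle \cD(\varphi +rf/2)\,\cD(\varphi -rf/2)\,\cD(\varphi )^{-2}\right\rangle _{\Lambda }.
\end{equation*}
So $Q_{12}(f)$ converges in law, with all moments. By Lemma \ref{second}, the
limit is a mixture over $\varphi $ of symmetric laws with variances
$2V_{\varphi }(f)$. This proves (\ref{variance}). The fourth moment of the limit
is at least $4\langle V_{\varphi }(f)^{2}\rangle _{\Lambda }$, and by part 2 of
Lemma \ref{corr} it is at most $C\Vert \nabla f\Vert _{2}^{4}$.
\end{proof}

\section{The probability of bad sites\label{sec-bad}}

By solving a Poisson equation near each site, we obtain the following
proposition. Its proof fixes the constant $\lambda $.

\begin{proposition}
\label{sparse}Let $\mathcal{A}\subset \Z^{2}$ be a finite set whose points are
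congruent modulo $20$. For every $\Lambda $ and $L$, the probability under
$\langle \cdot \rangle _{\Lambda }$ that all sites of $\mathcal{A}$ are bad is at
most $(C/L)^{|\mathcal{A}|}$.
\end{proposition}

We split $\Gamma =\Gamma _{0}+\Gamma _{1}$, where
\begin{equation}
\Gamma _{0}(x)=\frac{1}{4N}\int_{0}^{1}(\Psi _{0}-\Psi _{\mu r})(x/r)\frac{dr}{r}.  \label{Gamma0}
\end{equation}
The integrand is positive semidefinite, and
$0\leq |p|^{4}\widehat{\Gamma }_{1}(p)\leq C$. Let $\varphi _{0}$ be a centred
Gaussian field with covariance $\Gamma _{0}$. It has range of dependence $1$,
and $2\Gamma _{0}(0)=\theta \log \mu +O(1)$. The functions
\begin{equation}
W_{\pm }=\exp (\pm 2\varphi _{0}-2\Gamma _{0}(0))  \label{chaos}
\end{equation}
have mean one. They satisfy the usual moment bounds of Gaussian multiplicative
chaos (\cite{K}), uniformly in $\mu $.

\begin{lemma}
\label{moments}For a square $b$ of side $\ell \leq 1$,
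\begin{equation*}
\E\,W_{\pm }(b)^{3/2}\leq C\ell ^{21/8},\qquad \E\,W_{\pm }(b)^{-1}\leq C\ell ^{-3}.
\end{equation*}
\end{lemma}

\begin{proof}
Splitting (\ref{Gamma0}) at $r=\ell $, we write
$\pm 2\varphi _{0}=\phi ^{\prime }+\phi ^{\prime \prime }$ with independent
terms. Since $N\geq 2$, the variance of $\phi ^{\prime \prime }$ is at most
$\log (1/\ell )$, and the covariance $\Gamma ^{\prime }$ of $\phi ^{\prime }$
satisfies $|\Gamma ^{\prime }(x)|\leq \log _{+}(\ell /|x|)+C$. Let
$d\nu =\ell ^{-2}1_{b}e^{\phi ^{\prime }-\Gamma ^{\prime }(0)/2}dx$ and $Z=\nu (b)$.
For $p=3/2$ or $p=-1$, Jensen's inequality for $\nu /Z$ gives
\begin{equation*}
\E\,W_{\pm }(b)^{p}\leq \ell ^{2p-p(p-1)/2}\,\E Z^{p}.
\end{equation*}
We have $\E Z=1$ and $\E Z^{2}\leq C$, which settles $p=3/2$.

For $p=-1$ we use an argument of Talagrand (see \cite{CH}). Since
$\E(\nu ,\Gamma ^{\prime }\nu )\leq C$, the Paley--Zygmund inequality shows that
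the event $\{Z\geq 1/2,\ (\nu ,\Gamma ^{\prime }\nu )\leq C^{\prime }\}$ has
probability at least $c$ for a large constant $C^{\prime }$. If $\phi ^{\prime }$
lies in this event and $h$ has Cameron--Martin norm $r$, then
\begin{equation*}
\log Z(\phi ^{\prime }+h)\geq \log Z+Z^{-1}\int h\,d\nu \geq -\log 2-2\sqrt{C^{\prime }}\,r.
\end{equation*}
By Gaussian isoperimetry, $\log Z<-r$ has probability at most $Ce^{-cr^{2}}$.
So $\E Z^{-1}\leq C$.
\end{proof}

\begin{proof}
(of Proposition \ref{sparse}). By Proposition \ref{limit}, it suffices to prove
the bound for $\mathbb{P}_{\eps}$. By (P2) we can write
\begin{equation*}
\varphi =\varphi _{0}+\psi ,\qquad \psi =\varphi _{1}+2\Gamma \sum_{a}Q_{a},
\end{equation*}
where $\varphi _{1}$ is Gaussian with covariance $\Gamma _{1}$, and
$\varphi _{0},\varphi _{1},Q$ are independent.

Fix $\chi \in C_{c}^{\infty }(\Omega _{5}(0))$ equal to $1$ on $\Omega _{4}(0)$. For
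$x\in \Omega _{4}(j)$ put
\begin{equation*}
q_{j,x}(y)=\frac{1}{2\pi }\chi (y-j)\log |x-y|,\qquad \psi _{j}(x)=(\psi ,\Delta q_{j,x}).
\end{equation*}
Then $\psi _{j}$ solves the Poisson equation $\Delta \psi _{j}=\Delta \psi $ in
$\Omega _{4}(j)$. We claim that for all points $x_{j}\in \Omega _{3}(j)$ and all
signs $s_{j}$,
\begin{equation}
\E\prod_{j\in \mathcal{A}}e^{2s_{j}\psi _{j}(x_{j})}\leq C^{|\mathcal{A}|}.  \label{expmoment}
\end{equation}

Let $q=2\sum_{j}s_{j}q_{j,x_{j}}$ and $\gamma =-\frac{\mu ^{2}}{2N}q\cdot (1,\dots ,1)$.
The terms of $q$ have disjoint supports, so $\Vert q\Vert _{2}^{2}\leq C|\mathcal{A}|$.
Each component of $\cC^{\mu }\gamma $ equals $2\Gamma \Delta q$. By
(\ref{compare}), the left side of (\ref{expmoment}) is at most
\begin{equation*}
e^{\frac{1}{2}(\Delta q,\Gamma _{1}\Delta q)}\,e^{\frac{1}{2}(\gamma ,(\cC^{\mu }-\cC_{1})\gamma )}\,
\E^{\cC_{1}}e^{Q(f)},\qquad f=\cC_{1}\gamma .
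\end{equation*}
The symbol of $(\cC^{\mu }-\cC_{1})\Pi $ is at most
$\int_{1}^{\infty }r\Phi (r\mu )dr\leq C\mu ^{-4}$. So the first two factors are
at most $C^{|\mathcal{A}|}$. For the third, we have
\begin{equation*}
f_{a}=-\frac{1}{2N}Y\ast q,\qquad Y(x)=\mu ^{2}\int_{0}^{1}\Psi _{\mu r}(x/r)\frac{dr}{r}.
\end{equation*}
The kernel $Y$ is supported in the unit disc, and
\begin{equation*}
0\leq \int Y\leq 4\pi ,\qquad |Y(x)|\leq C\mu ^{2}\,\frac{1+\log _{+}(1/\mu |x|)}{(1+\mu |x|)^{4}}.
\end{equation*}
Take $X=\{x_{j}\}$. In $\Omega _{7}(j)$ we have $q=\frac{s_{j}}{\pi }\log d+O(1)$,
and the bound on $Y$ gives
$\int |Y(y-y^{\prime })|\,|\log d(y^{\prime })-\log \tau _{d(y)}|\,dy^{\prime }\leq C$.
Therefore
\begin{equation*}
|f_{a}|\leq 2\theta \log (1/\tau _{d})+C,\qquad |\nabla f|\leq C\mu ,
\end{equation*}
and $f$ is supported within distance $13$ of $X$. So part 2 of Corollary
\ref{laplace} applies with a constant $A$ depending only on $N$. We fix
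$\lambda $ small enough for this $A$, and (\ref{expmoment}) follows.

In Definition \ref{good} take $\tilde{\varphi}=\varphi _{0}+\psi _{j}$ and the
functions (\ref{chaos}). Then
\begin{equation*}
w_{\pm }=me^{2\Gamma _{0}(0)}W_{\pm }e^{\pm 2\psi _{j}},
\end{equation*}
and $me^{2\Gamma _{0}(0)}$ is comparable to $m\mu ^{\theta }=\lambda $. This is
where the scale (\ref{scale}) enters the lower bound on the mass. Let $L_{j}$
be the left side of (\ref{good-ineq}). Given $\psi $, the variables $L_{j}$,
$j\in \mathcal{A}$, are independent. By Lemma \ref{moments},
\begin{equation*}
\E(L_{j}\mid \psi )\leq C\int_{\Omega _{3}(j)}\cosh 2\psi _{j}
+C\sum_{\ell =1,\frac{1}{2},\frac{1}{4},\dots }\ell ^{-2}(\ell ^{3}+\ell ^{17/8})
\leq C\int_{\Omega _{3}(j)}\cosh 2\psi _{j}.
\end{equation*}
By (\ref{expmoment}), $\E\prod_{j}L_{j}\leq C^{|\mathcal{A}|}$. Since $L_{j}\geq L$ at
a bad site, Markov's inequality completes the proof.
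\end{proof}

\section{The pion mass and the condensate\label{sec-mass}}

We fix $f_{0}\in C_{c}^{\infty }(B_{2}(0))$ with $0\leq f_{0}\leq 1$ and $f_{0}=1$ on
$B_{1}(0)$, and put $f_{r}=f_{0}((\cdot -x_{0})/r)$. By Lemma \ref{second},
\begin{equation}
m^{2}\Vert 1_{B_{r}(x_{0})}S1_{\Lambda \setminus B_{2r}(x_{0})}\Vert _{\HS}^{2}\leq V_{\varphi }(f_{r}).
\label{annulus}
\end{equation}
By (\ref{fourth}), the right side has second moment at most $C$, for every $r$.

\medskip

\begin{proof}
(of Theorem \ref{decay}). In our units $M$ is a constant. For bounded $R$,
(\ref{decay-est}) follows from (\ref{annulus}). For large $R$, by covering and
translation it suffices to treat $x_{0}=0$, with $B_{1}(0)$ in place of
$B_{1/M}(0)$.

Let $n=\lfloor R/2\rfloor $. If $P_{n}(0)\leq n/2$, then some self-avoiding path
of $n$ steps from $0$ contains at least $n/2$ bad sites. At least $n/800$ of
them are congruent modulo $20$. By Proposition \ref{sparse}, this event has
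probability at most
\begin{equation*}
8^{n}2^{n+1}(C/L)^{n/800}\leq e^{-n},
\end{equation*}
if $L$ is a large constant. By (\ref{annulus}) and the Cauchy--Schwarz
inequality, it contributes at most $Ce^{-n/2}$ to (\ref{decay-est}). On its
complement we apply Proposition \ref{agmon}.
\end{proof}

For the upper bound in (\ref{law}) we need an estimate at short distances.

\begin{lemma}
\label{short}For $0<r\leq 1$ and all $x_{0}$ and $\Lambda $, we have
$\cV_{\Lambda }(f_{r})\leq C(r^{2}+r/\mu )$.
\end{lemma}

\begin{proof}
Apply (\ref{compare}) to $\gamma =t\gamma _{f_{r}}$, where $\gamma _{f}$ is defined
in (\ref{gammaf}) and $t>0$ is a small constant. Let $k$ be the Schwartz
function with $\hat{k}(p)=\frac{1}{4\pi }\int_{|p|}^{\infty }s\Phi (s)ds$. Then
\begin{equation*}
(\gamma ,(\cC^{\mu }-\cC_{1})\gamma )\leq C\Vert f_{r}\Vert _{1}^{2}\leq Cr^{4},\qquad
\cC_{1}\gamma =t(f_{r}-k\ast f_{r})\cdot (1,-1,0,\dots ,0).
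\end{equation*}
By part 1 of Corollary \ref{laplace},
$\E^{\cC^{\mu }}e^{tQ_{12}(f_{r})}\leq 1+C(r^{2}+r/\mu )$. Since $Q_{12}(f_{r})$ is
symmetric, the lemma follows from (\ref{variance}).
\end{proof}

\begin{proof}
(of Theorem \ref{main}). By (\ref{variance}) and Lemma \ref{corr}, the quadratic
forms $\cV_{\Lambda }$ increase with $\Lambda $ and are bounded by
$\Vert \nabla f\Vert _{2}^{2}/4\pi $. Their limit $\cV$ does not depend on the
exhaustion, so it is invariant under translations and rotations. For
$f,f^{\prime }$ with disjoint supports, polarization gives
\begin{equation}
\cV_{\Lambda }(f,f^{\prime })=-m^{2}\int G_{\Lambda }(x,y)f(x)f^{\prime }(y).  \label{polar}
\end{equation}
Since $G_{\Lambda }\geq 0$, this proves the vague convergence to a measure
$dx\,G(dh)$ with $G$ rotation invariant. By (\ref{annulus}), Lemma \ref{short}
and Theorem \ref{decay},
\begin{equation}
m^{2}G(\{|h|>r\})\leq C\Big( 1+\frac{1}{\mu r}\Big) e^{-cr}\qquad (r>0).  \label{tail}
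\end{equation}

Next we bound $G$ from below. For fixed $f$ and $r\leq 1$, Lemma \ref{short}
shows that the region $3r<|x-y|\leq 6r$ contributes at most $C_{f}\,r$ to
$\cV_{\Lambda }(f)$. Large distances are controlled by Theorem \ref{decay}. So no
mass is lost in the limit, and
\begin{equation*}
\cV(f)=\frac{m^{2}}{2}\int \Vert f-f(\cdot +h)\Vert _{2}^{2}\,G(dh)
\leq \frac{m^{2}}{2}\Vert \nabla f\Vert _{2}^{2}\int |h|^{2}G(dh).
\end{equation*}
Take $f=f_{0}(m\,\cdot )$ and $\Lambda =B_{3/m}(0)$. By part 3 of Lemma \ref{corr}
and Lemma \ref{bosonize}, $\cV(f)\geq \cV_{\Lambda }(f)\geq V_{0}(f)$. By scaling,
$V_{0}(f)$ is an absolute constant, and it is positive by (\ref{comm}). Hence
$m^{2}\int |h|^{2}G(dh)\geq c$. By (\ref{tail}), the regions $|h|\leq r_{0}$ and
$|h|\geq 1/r_{0}$ contribute at most $Cr_{0}$ to this quantity. So for a small
constant $r_{0}$,
\begin{equation}
m^{2}G(\{|h|>r_{0}\})\geq c.  \label{lower}
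\end{equation}

It remains to use reflection positivity. Let $\Lambda $ be a disc centred at
$0$, let $\Lambda _{\delta }=\Lambda \cap \{|x_{1}|>\delta \}$, and let $f$ be
supported in $x_{1}>0$. Part 4 of Lemma \ref{corr} gives
$\cV_{\Lambda _{\delta }}(f,f^{\ast })\leq 0$. As $\delta \rightarrow 0$, the
quantities (\ref{det}) and (\ref{comm}) converge for each $\varphi $. The
majorant (\ref{majorant}) holds for $\cD$ uniformly in $\delta $, because by
(\ref{det}) $\cD$ is bounded on bounded subsets of $C^{1/2}(\Lambda ^{\prime })$
uniformly in $\delta $. By Fatou's lemma and monotonicity,
$\cV_{\Lambda _{\delta }}\rightarrow \cV_{\Lambda }$. Therefore $\cV(f,f^{\ast })\leq 0$.

Take $f(x)=a(x_{1})\chi (x_{2}/R)$ with $a\in C_{c}^{\infty }(0,\infty )$ and
$\chi \in C_{c}^{\infty }(\R)$, divide by $R$, and let $R\rightarrow \infty $. By
(\ref{polar}),
\begin{equation*}
\int (a\ast a)(h_{1})\,G(dh)\geq 0.
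\end{equation*}
By (\ref{tail}), this extends to linear combinations $a$ of the functions
$1_{(t,\infty )}$, $t>0$. Hence the continuous function
\begin{equation*}
H(t)=m^{2}\int (h_{1}-t)_{+}\,G(dh)
\end{equation*}
satisfies $H(s+t)^{2}\leq H(2s)H(2t)$. By (\ref{tail}), (\ref{lower}) and rotation
invariance,
\begin{equation*}
H(r_{0}/4)\geq c,\qquad H(t)\leq Ce^{-ct}\quad (t\geq r_{0}/8).
\end{equation*}
So $H$ is positive and $\log H$ is convex. Its negative right derivative
$m^{2}G(\{h_{1}>t\})/H(t)$ decreases to a limit $M^{\prime }$, and
\begin{equation*}
c\leq M^{\prime }\leq \frac{8}{r_{0}}\log \frac{H(r_{0}/8)}{H(r_{0}/4)}\leq C.
\end{equation*}
It follows that $t^{-1}\log H(t)$ and $t^{-1}\log G(\{h_{1}>t\})$ both tend to
$-M^{\prime }$. Thus $M_{\pi }=M^{\prime }$. Since $M$ is a constant in our units,
this proves (\ref{law}).
\end{proof}

\begin{proof}
(of Corollary \ref{condensate}). We have $1/g=\sqrt{N/\pi }\,\mu ^{-1}$, which is
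less than $r_{0}$ when $m/g$ is small. By (\ref{tail}) and (\ref{lower}),
$c\leq m\Sigma \leq C$ in our units. Restoring the unit of length gives
$cM^{2}\leq m\Sigma \leq CM^{2}$.
\end{proof}

\end{document}
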